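\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Two-dimensional ideal MHD]{H\"older continuous dissipative solutions of the two-dimensional ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct H\"older continuous periodic solutions of the planar ideal MHD equations with prescribed energy and cross helicity, whose magnetic field can be kept uniformly close to a nonzero constant. We also prove an h-principle, and deduce that every smooth initial datum has infinitely many global H\"older continuous weak solutions.
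\end{abstract}

\maketitle

\section{Introduction}

Ideal magnetohydrodynamics (MHD) describes a perfectly conducting inviscid fluid together with the magnetic field that it carries. Its two-dimensional version is a basic model of plasma turbulence. There one expects \emph{selective decay}: as viscosity and resistivity vanish, energy continues to be lost while the mean-square magnetic potential is conserved (see \cite{Bi}).

We study the system
\begin{equation}\label{mhd}
\begin{cases}
\partial_tu+\dv(u\otimes u-B\otimes B)+\nabla p=0,\\
\partial_tB+\dv(B\otimes u-u\otimes B)=0,\\
\dv u=\dv B=0
\end{cases}
\end{equation}
on $I\times\T^2$, where $I$ is a closed interval and $\T^2=\R^2/\Z^2$. The velocity $u$ and the magnetic field $B$ both take values in $\R^2$, and $p$ is the total pressure. The second equation is the induction equation.

Smooth data give a smooth solution for a short time (see \cite{Sc}). Such a solution conserves the Els\"asser energies
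\[
E^\pm(u,B)(t)=\int_{\T^2}|u\pm B|^2\,dx,
\]
or equivalently the energy $\frac14(E^++E^-)$ and the cross helicity $\frac14(E^+-E^-)$. We call a continuous pair $(u,B)$ a weak solution if \eqref{mhd} holds in distributions, the first equation being tested only with divergence-free fields. Caflisch, Klapper and Steele \cite{CKS} showed that $E^\pm$ are still conserved when the H\"older exponent exceeds $\frac13$.

When $B=0$, \eqref{mhd} is the Euler system. De Lellis and Sz\'ekelyhidi constructed bounded and then continuous Euler flows that do not conserve energy \cite{DS1,DS2}, the latter by an iteration modelled on that of Nash \cite{Na}. Choffrut \cite{Ch} treated the planar case. Onsager's exponent $\frac13$ was reached by Isett \cite{Is} in three dimensions (see also \cite{BDSV}) and by Giri and Radu \cite{GR} in two.

Much is also known for MHD in three dimensions. Solutions with a translation symmetry were built in \cite{BLN,MNY1}. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS} constructed bounded solutions with compact support, and Beekie, Buckmaster and Vicol \cite{BBV} constructed finite-energy solutions that do not conserve magnetic helicity. H\"older continuous solutions with nonzero helicity and nonconstant energy are due to Enciso, Pe\~nafiel-Tomico and Peralta-Salas \cite{EPP}. Giardi and Sz\'ekelyhidi \cite{GS} reached every exponent below $\frac15$.

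For the planar system the known results point to rigidity. Faraco and Lindberg \cite{FL} (see also \cite{FLS}) proved that the mean-square magnetic potential is conserved throughout the energy class. They deduced that no solution with $B\not\equiv0$ has compact support in time, and they showed that the $\Lambda$-convex hull has empty interior. Miao, Nie and Ye \cite{MNY2} obtained non-uniqueness for the planar viscous and resistive system, in classes of unbounded functions. One can of course place a wild Euler flow in a region where $B$ vanishes. To our knowledge, it has remained open whether a continuous, or even bounded, solution of \eqref{mhd} can dissipate energy when $B$ stays away from zero. We show that it can.

Our starting point is the method of T.~Tao and L.~Zhang \cite{TZ} for the Boussinesq equations with vertical viscosity, which draws on \cite{Na,IV,LX}. They use plane waves whose phases are constant in the vertical direction, so that the second vertical derivative falls only on the amplitudes. They then remove the stress one rank-one piece at a time. In Lagrangian variables the magnetic tension is also a second derivative in a single direction, that of $B$. We therefore use phases that are almost constant along field lines. In the plane such waves produce only the stresses $\pm B\otimes B$. The new step is to bend the field lines first with an Alfv\'en wave, which creates no stress, and to run a second wave along the bent lines. This produces the missing direction.

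Below, $C^\alpha$ is the space of bounded functions that are uniformly $\alpha$-H\"older in $(t,x)$, $\|\cdot\|_0$ is the supremum norm, and
\[
\|f\|_{-1}:=\sup_{t\in I}\ \sup_{\|\nabla\phi\|_0\le1}\Big|\int_{\T^2}f(t,x)\cdot\phi(x)\,dx\Big|.
\]
There is an absolute constant $\alpha>0$ for which the following statements hold.

\begin{theorem}\label{t1}
Let $(\bar u,\bar B)$ be a smooth solution of \eqref{mhd} on $[0,T]\times\T^2$ with $\bar B\not\equiv0$. Let $e^\pm$ be smooth positive functions on $[0,T]$, and let $\eta>0$. Then there is a weak solution $(u,B)\in C^\alpha([0,T]\times\T^2)$ with
\begin{gather*}
E^\pm(u,B)(t)=E^\pm(\bar u,\bar B)+e^\pm(t)\quad\text{for all }t\in[0,T],\\
\|(u-\bar u,B-\bar B)\|_0\le C\max_\pm\|e^\pm\|_0^{1/2},\qquad |B|\ge|\bar B|-\eta .
\end{gather*}
The constant $C$ depends only on $\bar B$.
\end{theorem}

In particular, there are solutions with strictly decreasing energy that are uniformly as close as we like to the equilibrium $u=0$, $B=(1,0)$.

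\begin{theorem}\label{t2}
Let $\bar u,\bar B$ be smooth divergence-free fields on $I\times\T^2$, bounded with their derivatives up to order two. Assume that they satisfy the induction equation and that $\int\bar u\,dx$ is constant. Then there is $C$ such that for every $\eta>0$ there is a weak solution $(u,B)\in C^\alpha(I\times\T^2)$ with
\[
\|(u,B)\|_0\le C,\qquad \|(u-\bar u,B-\bar B)\|_{-1}\le\eta .
\]
Moreover, $(u,B)(t)=(\bar u,\bar B)(t)$ whenever $(\bar u,\bar B)$ solves \eqref{mhd} on $(t-\eta,t+\eta)\cap I$.
\end{theorem}

\begin{corollary}\label{c1}
{\rm(i)} Every smooth divergence-free datum has infinitely many weak solutions in $C^\alpha([0,\infty)\times\T^2)$.

{\rm(ii)} Every smooth divergence-free datum is a uniform limit of data that have, on some interval $[0,T]$, uncountably many $C^\alpha$ weak solutions with $E^+$ and $E^-$ nonincreasing. One of these solutions conserves $E^\pm$.
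\end{corollary}

\begin{remark}
If $B$ has mean zero, then $B=\nabla^\perp\psi$ for a mean-zero function $\psi\in C^1$ with $\partial_t\psi+u\cdot\nabla\psi=0$. Hence $\int\psi^2dx$ is constant, and Theorem \ref{t1} gives continuous solutions that exhibit selective decay.
\end{remark}

\begin{remark}
The two equations assumed in Theorem \ref{t2} are necessary. The mean velocity is conserved by weak solutions. Along a bounded sequence of solutions the normalized potentials $\psi$ on $I\times\R^2$ are equi-Lipschitz, so the induction equation $\partial_t\psi+\dv(u\psi)=0$ passes to weak limits.
\end{remark}

\begin{remark}
The exponent $\alpha$ is very small and we do not compute it. The sharp exponent remains open. No energy inequality is claimed in Corollary \ref{c1}(i).
\end{remark}

\section{Setup and plan of the paper}

We write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $(\dv A)_i=\partial_jA_{ij}$. Let $\mathbb P$ be the projection onto divergence-free fields of mean zero, and set
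\[
\cR f:=\nabla v+(\nabla v)^T,\qquad v=\Delta^{-1}\mathbb Pf.
\]
Then $\cR f$ is symmetric and trace-free, $\dv\cR f=\mathbb Pf$, and $\cR$ annihilates gradients.

\begin{definition}
A smooth pair $z=(u,B)$ on $I\times\T^2$ is a \emph{subsolution} if it satisfies the last two lines of \eqref{mhd} and $\int u\,dx$ is constant. Its force and its stress are
\[
F(z):=\partial_tu+u\cdot\nabla u-B\cdot\nabla B,\qquad R(z):=\cR F(z).
\]
\end{definition}

Since $F(z)$ has mean zero, there is a pressure $p$ with
\begin{equation}\label{stress}
\partial_tu+\dv(u\otimes u-B\otimes B)+\nabla p=\dv R(z).
\end{equation}
No error is ever allowed in the induction equation.

\subsection{Notation and the main propositions}
We let $\|f\|_k$ be the largest supremum norm of a space-time derivative of $f$ of order at most $k$, and $|z|=\max(|u|,|B|)$. Unless we say otherwise, $C$ is an absolute constant. There are absolute constants $M\ge1$, $N\ge2$ and $0<\delta_*\le\frac12$ for which the next two propositions hold.

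\begin{proposition}\label{p1}
Let $0<\delta\le\delta_*$ and $\delta\le r\le1$. Let $z$ be a subsolution with
\[
\|z\|_0\le1,\qquad\|z\|_2\le\delta^{-1},\qquad\|R(z)\|_0\le r.
\]
Then there is a subsolution $\tilde z$ with
\[
\|R(\tilde z)\|_0\le\delta,\quad\|\tilde z-z\|_0\le Mr^{1/3},\quad\|\tilde z-z\|_{-1}\le\delta,\quad\|\tilde z\|_2\le\delta^{-N}.
\]
The value $\tilde z(t)$ depends only on $r$, $\delta$ and the restriction of $z$ to $[t-\delta,t+\delta]\cap I$. It equals $z(t)$ if $R(z)$ vanishes on that interval.
\end{proposition}

\begin{proposition}\label{p2}
Let $0<\delta\le\delta_*$ and $\delta\le d\le\frac14$. Let $z$ be a subsolution with $\|z\|_0\le1$ and $\|z\|_2\le\delta^{-1}$. Assume that for each $t$ there is a disc of radius $d$ on which $|B(t,\cdot)|\ge\delta$. Let $\rho^\pm:I\to[0,d^2]$ have Lipschitz constant at most $\delta^{-2}$. Then there is a subsolution $\hat z=(\hat u,\hat B)$ with
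\begin{gather*}
\|R(\hat z)-R(z)\|_0\le\delta,\qquad\|E^\pm(\hat z)-E^\pm(z)-\rho^\pm\|_0\le\delta,\qquad|\hat B|\ge|B|-\delta,\\
\|\hat z-z\|_0\le Md^{-1}\max_\pm\|\rho^\pm\|_0^{1/2}+\delta,\qquad\|\hat z\|_2\le\delta^{-N}.
\end{gather*}
The value $\hat z(t)$ depends only on $\delta$ and the restrictions of $z,\rho^\pm$ to $[t-\delta,t+\delta]\cap I$.
\end{proposition}

We first deduce the results of Section 1, with $\alpha=1/(9N^5)$. We use the scaling $z\mapsto\kappa z(\kappa t,x)$, which multiplies $R$ and $E^\pm$ by $\kappa^2$. We put $\delta_{k+1}=\delta_k^N$, where $\delta_0$ is small in terms of all the data.

\begin{proof}[Proof of Theorem \ref{t1}]
The induction equation is linear in $B$, so $\bar B(t)\not\equiv0$ for every $t$. By compactness there are $\beta>0$ and $0<d\le\frac14$ such that, at each time, $|\bar B|\ge\beta$ on some disc of radius $d$. Scaling does not change $d$. So we may assume, with $\bar z=(\bar u,\bar B)$, that
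\[
\|\bar z\|_0\le\tfrac14,\qquad Md^{-1}\max_\pm\|e^\pm\|_0^{1/2}\le\tfrac14 .
\]
Put $s_q=\delta_{2q}^{1/4}$. Starting from $z_0=\bar z$, we construct subsolutions $z_q$ with
\begin{equation}\label{ind}
\begin{gathered}
\|R(z_q)\|_0\le\delta_{2q},\qquad\|z_q\|_2\le\delta_{2q+1}^{-1},\\
h_q^\pm:=E^\pm(\bar z)+e^\pm-E^\pm(z_q)\ge s_q .
\end{gathered}
\end{equation}
Given $z_q$, apply Proposition \ref{p2} with $\delta=\delta_{2q+1}$ and $\rho^\pm=h_q^\pm-s_q$. Then apply Proposition \ref{p1} with $r=2\delta_{2q}$ and $\delta=\delta_{2q+2}$, and call the result $z_{q+1}$.

The second operation changes $E^\pm$ by at most $C\delta_{2q}^{1/3}\le s_q/4$. Hence $s_q/2\le h^\pm_{q+1}\le2s_q$, and \eqref{ind} holds for $q+1$. We also get
\begin{align*}
\|z_1-z_0\|_0&\le Md^{-1}\max_\pm\|e^\pm\|_0^{1/2}+C\delta_0^{1/3},\\
\|z_{q+1}-z_q\|_0&\le Cd^{-1}\delta_{2q-2}^{1/8}\qquad(q\ge1),
\end{align*}
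and $|B_{q+1}|\ge|B_q|-C\delta_{2q}^{1/3}$. The same bounds hold for the intermediate subsolution. For small $\delta_0$ all these subsolutions are therefore bounded by $1$ and satisfy $|B|\ge|\bar B|-\min(\eta,\beta/2)$. Moreover $0\le\rho^\pm\le d^2$, and $\rho^\pm$ has Lipschitz constant at most $C\delta_{2q+1}^{-1}+\|e^\pm\|_1$. So the propositions do apply at every step.

Since $\|z_{q+1}-z_q\|_1\le2\delta_{2q-2}^{-N^5}$ and $(1-\alpha)/8>\alpha N^5$, interpolation shows that $z_q$ converges in $C^\alpha$. The limit is a weak solution by \eqref{stress}. It has the required energies because $h_q^\pm\to0$, and the two remaining bounds follow from those above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By scaling, assume that $z_0=(\bar u,\bar B)$ satisfies $\|z_0\|_0\le\frac14$ and $\|R(z_0)\|_0\le r_0:=(4M)^{-3}$. Put $r_k=\delta_k$ for $k\ge1$. Obtain $z_{k+1}$ from $z_k$ by Proposition \ref{p1} with $(r,\delta)=(r_k,\delta_{k+1})$. For small $\delta_0$ we have $\|z_k\|_0\le1$ for all $k$. For $k\ge1$,
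\[
\|z_{k+1}-z_k\|_0\le M\delta_k^{1/3},\qquad\|z_{k+1}-z_k\|_1\le2\delta_k^{-N^2}.
\]
So $z_k$ converges in $C^\alpha$ to a weak solution $z$, with $\|z-z_0\|_{-1}\le\sum_{k\ge1}\delta_k$. Furthermore $z(t)=z_0(t)$ if the distance from $t$ to the time support of $R(z_0)$ exceeds this sum. The sum tends to zero with $\delta_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
(i) Let $(u,B)$ be the smooth solution on a short interval $[0,2t_0]$, and let $U$ be the mean of $u$. Choose a smooth divergence-free $\bar u$ of mean $U$, equal to $u$ on $[0,t_0]$ and to $U$ for $t\ge3t_0$. Solve the induction equation for $\bar B$ with the given initial field. For $t\ge3t_0$ this field is only translated, so Theorem \ref{t2} applies on $[0,\infty)$. For $\eta<t_0$ the solutions obtained have the given datum. Since $\bar u(2t_0)$ can be any smooth divergence-free field of mean $U$, there are infinitely many of them.

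(ii) After a small change of the datum we may assume that $B\not\equiv0$. Let $\bar z$ be its smooth solution on $[0,T]$. Let $0\le h\le\frac12$ be smooth and nondecreasing, with $h=0$ on $[0,T/2]$ and $h(T)>0$. Run the proof of Theorem \ref{t1} with $e^\pm=\eta^2(1-sh)$, using the same parameters for all $s\in[0,1]$. Both propositions are local in time, so for small $\delta_0$ the resulting solutions agree on $[0,T/4]$. Their energies differ at time $T$, and their common datum is within $C\eta$ of $\bar z(0)$.
\end{proof}

\subsection{Outline of the construction}
We obtain $\tilde z$ by moving $z$ with two area-preserving maps:
\[
\tilde z=\Psi_*\Phi_*z .
\]
This keeps the induction equation exact, a device used in three dimensions in \cite{EPP,GS}. The map $\Phi$ is made of building blocks supported in small disjoint space-time boxes. As in \cite{DS1}, each block is designed for a constant state, and for this reason the iteration loses no derivatives. Blocks that would overlap in space act at different times. The map $\Psi$ corrects for the resulting oscillation in time, following Cheskidov and Luo \cite{CL} and Giri and Radu \cite{GR}.

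Section 3 contains the decomposition of the stress and some tools. We construct the blocks in Section 4 and $\tilde z$ in Section 5. Section 6 estimates the new force. The two propositions are proved in Sections 7 and 8.

\section{Preliminaries}

\subsection{Decomposition of symmetric matrices}
Let $g(\vartheta)=1+\frac12\cos\vartheta$. The mean of $g$ is $1$, and the mean of $1/g$ is
\[
m:=2/\sqrt3>1 .
\]
For a unit vector $b$ and $0<\varepsilon\le1$, set $n_\pm=(b\mp\varepsilon b^\perp)/\sqrt{1+\varepsilon^2}$ and
\begin{equation}\label{T}
T_0=-b\otimes b,\qquad T_\pm=(1+\varepsilon^2)\,b\otimes b+(m-1)\,n_\pm\otimes n_\pm .
\end{equation}
Note that $n_\pm\pm\varepsilon n_\pm^\perp=\sqrt{1+\varepsilon^2}\,b$.

\begin{lemma}\label{geo}
For every symmetric matrix $S$ there are $c_0,c_+,c_-\in[0,C|S|/\varepsilon]$ such that $c_0T_0+c_+T_++c_-T_--S$ is a multiple of $\Id$.
\end{lemma}

\begin{proof}
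A symmetric matrix $A$ is a multiple of $\Id$ exactly when $x(A)=b\cdot Ab-b^\perp\cdot Ab^\perp$ and $y(A)=b\cdot Ab^\perp$ vanish. We have $(x,y)(T_0)=(-1,0)$ and $(x,y)(T_\pm)=(X,\mp Y)$, where
\[
X=1+\varepsilon^2+(m-1)\frac{1-\varepsilon^2}{1+\varepsilon^2}\in[1,3],\qquad Y=\frac{(m-1)\varepsilon}{1+\varepsilon^2}\in\Big[\frac\varepsilon{20},1\Big].
\]
With $s=|x(S)|+|y(S)|$, take $c_\pm=(s\mp y(S))/(2Y)$ and $c_0=Xs/Y-x(S)$.
\end{proof}

\subsection{The operator $\cR$ and inverse divergences}

\begin{lemma}\label{log}
The operators $\mathcal K=\cR$ and $\mathcal K=\Delta^{-1}\nabla^\perp\cdot$ are bounded on $L^\infty(\T^2)$. For every smooth matrix field $A$, symmetric or not, and $0<\rho\le\frac14$,
\[
\|\mathcal K\dv A\|_0\le C\log(1/\rho)\|A\|_0+C\rho\|\dv A\|_0 .
\]
\end{lemma}

\begin{proof}
Both symbols are smooth away from zero and homogeneous of degree $-1$. So the kernel satisfies $|K(x)|\le C|x|^{-1}$ and $|\nabla K(x)|\le C|x|^{-2}$. Cut it smoothly at distance $\rho$. The inner part has $L^1$ norm at most $C\rho$. The gradient of the outer part has $L^1$ norm at most $C\log(1/\rho)$, and there we integrate by parts.
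\end{proof}

\begin{lemma}\label{square}
Let $f$ be a smooth vector field of mean zero, compactly supported in $(-2,2)^2$. Then $f=\dv A$, where $A$ is smooth, compactly supported in the same square, and $\|A\|_0\le C\|f\|_0$.
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty(-2,2)$ of integral one, and let $\bar f(x_2)=\int f\,dx_1$. The columns of $A$ are
\[
\int_{-2}^{x_1}\big(f(s,x_2)-\phi(s)\bar f(x_2)\big)ds\quad\text{and}\quad\phi(x_1)\int_{-2}^{x_2}\bar f(s)\,ds.\qedhere
\]
\end{proof}

We shall also use an identity for oscillatory functions. Let $G(t,x,\vartheta)$ be vector-valued, $2\pi$-periodic and of mean zero in $\vartheta$. Assume that $\nabla\phi\ne0$ on its support, and put $\tilde G=\partial_\vartheta^{-1}G\otimes\nabla\phi/|\nabla\phi|^2$. Then
\begin{equation}\label{osc}
G(t,x,\lambda\phi)=\lambda^{-1}\dv\big(\tilde G(t,x,\lambda\phi)\big)-\lambda^{-1}(\dv_x\tilde G)(t,x,\lambda\phi).
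\end{equation}

\subsection{Area-preserving maps}
To a divergence-free pair $z=(u,B)$ we attach the space-time vector fields
\[
D=\partial_t+u\cdot\nabla,\qquad\cB=B\cdot\nabla .
\]
The induction equation says that $D$ and $\cB$ commute. Let $\Phi(t,\cdot)$ be a smooth family of diffeomorphisms with Jacobian one. Inverses and compositions are taken at fixed $t$. We define
\[
\Phi_*z:=\big((D\Phi)\circ\Phi^{-1},\ (\cB\Phi)\circ\Phi^{-1}\big).
\]
The vector fields attached to $\Phi_*z$ are the push-forwards of $D$ and $\cB$ under $(t,x)\mapsto(t,\Phi(t,x))$. So they are divergence-free, and they commute if $D$ and $\cB$ do. By the chain rule $F(\Phi_*z)\circ\Phi=(D^2-\cB^2)\Phi$, that is,
\begin{equation}\label{force}
F(\Phi_*z)\circ\Phi=\nabla\Phi\,F(z)+\partial_t^2\Phi+2u\cdot\nabla\partial_t\Phi+(u\otimes u-B\otimes B):\nabla^2\Phi .
\end{equation}
For any matrix field $Z$, the Piola identity gives
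\begin{equation}\label{piola}
\big(\nabla\Phi\dv Z+Z:\nabla^2\Phi\big)\circ\Phi^{-1}=\dv\big((\nabla\Phi\,Z\,\nabla\Phi^T)\circ\Phi^{-1}\big).
\end{equation}

Given a function $H(t,x)$, let $\Phi^s(t,\cdot)$ be the flow of $\nabla^\perp H(t,\cdot)$, with $t$ as a parameter. We call $\Phi=\Phi^1$ \emph{the map generated by $H$}.

\begin{lemma}\label{ham}
If $\Phi$ is generated by $H$, then
\[
\Phi_*z-z=\Big(\nabla^\perp\!\int_0^1(DH)\circ\Phi^{-s}ds,\ \nabla^\perp\!\int_0^1(\cB H)\circ\Phi^{-s}ds\Big).
\]
In particular, if $H$ is periodic, $\Phi_*$ maps subsolutions to subsolutions.
\end{lemma}

\begin{proof}
Let $V=\nabla^\perp H$. Then $\frac d{ds}\Phi^s_*D=\Phi^s_*[D,V]$. Since $\dv u=0$,
\[
[D,V]=\partial_tV+u\cdot\nabla V-V\cdot\nabla u=\nabla^\perp(DH).
\]
The map $\Phi^s$ has Jacobian one, so it pushes $\nabla^\perp f$ forward to $\nabla^\perp(f\circ\Phi^{-s})$. Now integrate in $s$. The proof for $\cB$ is the same.
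\end{proof}

\section{The construction of the building blocks}

In this section $(t,x)$ lies in $Q=(-1,1)^3$, and all objects depend on a small $\delta$ and on other parameters. We call a family of functions \emph{moderate} if for each $k$ there is an exponent $n_k$, independent of all parameters, such that $\|f\|_k\le\delta^{-n_k}$. Derivatives, products and compositions of moderate families are moderate. The exponents in the conclusions below depend only on the exponents in the hypotheses.

\subsection{A single wave}

\begin{lemma}\label{wave}
Let the divergence-free pair $z$ and the functions $a\in C_c^\infty(Q)$ and $\varphi,\sigma\in C^\infty(Q)$ be moderate, with $|\nabla\varphi|\ge\frac12$ on $\supp a$. Consider one of two cases.
\begin{itemize}
\item[(A)] Alfv\'en wave: $D\varphi=\pm\cB\varphi$. Put $\lambda=\mu$, $\theta=\mu\varphi$, $\omega=D\varphi$, $\zeta=\cB\varphi$.
\item[(T)] Transverse wave: $D\varphi=\cB\varphi=0$. Put $\lambda=\mu^2$, $\theta=\mu^2\varphi+\mu\sigma$, $\omega=D\sigma$, $\zeta=\cB\sigma$.
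\end{itemize}
Fix $K$, and let $\mu$ be a sufficiently large fixed power of $\delta^{-1}$. Let $\Phi$ be generated by $H=-(\lambda\mu)^{-1}a\cos\theta$. Then $\Phi^{\pm1}$ are moderate and equal the identity outside $\supp a$, and
\begin{gather}
\big\|\Phi_*z-z-a\cos\theta\,(\omega\nabla^\perp\varphi,\ \zeta\nabla^\perp\varphi)\big\|_0\le\delta^K,\label{w1}\\
F(\Phi_*z)-F(z)=\dv\Big(\tfrac12a^2(\omega^2-\zeta^2)\nabla^\perp\varphi\otimes\nabla^\perp\varphi+Y\Big)+f.\label{w2}
\end{gather}
Here $Y$ and $f$ are smooth and supported in $\supp a$, and $\|Y\|_0+\|f\|_0\le\delta^K$.
\end{lemma}

\begin{proof}
Keep $\mu$ free at first. For a function $G(t,x,\vartheta)$, periodic in $\vartheta$, write $G=\cO(\gamma)$ if $G/\gamma$ is moderate with exponents independent of $\mu$. In both cases
\[
\theta=\lambda\phi,\qquad\phi=\varphi+\cO(\mu^{-1}),\qquad D\theta=\mu\omega,\qquad\cB\theta=\mu\zeta .
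\]

\emph{The perturbation.} Along the flow of $\nabla^\perp H$, the pair $(x,\vartheta)=(x,\theta(t,x))$ solves
\[
\dot x=\frac{a\sin\vartheta}{\mu}\nabla^\perp\phi-\frac{\cos\vartheta}{\lambda\mu}\nabla^\perp a,\qquad\dot\vartheta=-\frac{\cos\vartheta}{\mu}\nabla\phi\cdot\nabla^\perp a .
\]
Regard this as a system in the independent variables $(x,\vartheta)$. Its vector field is $\cO(\mu^{-1})$ and vanishes outside $\supp a$. Once $\mu$ exceeds a fixed power of $\delta^{-1}$, this field has $C^1$ norm at most one, and $|\nabla\phi|\ge\frac14$ on $\supp a$. By Gronwall's lemma and induction on the number of derivatives, the flow differs from the identity by $\cO(\mu^{-1})$ for $|s|\le1$. In particular $\Phi^{\pm1}$ are moderate when $\mu$ is a fixed power of $\delta^{-1}$.

We have $\lambda DH=a\omega\sin\theta-\mu^{-1}Da\cos\theta$. Therefore
\[
\int_0^1(DH)\circ\Phi^{-s}ds=\lambda^{-1}P(t,x,\theta),\qquad P=a\omega\sin\vartheta+\cO(\mu^{-1}),
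\]
and likewise with $\cB,\zeta$ in place of $D,\omega$. By Lemma \ref{ham}, $\Phi_*z-z=(w,w')$ is the value at $\vartheta=\theta$ of functions
\begin{equation}\label{W}
W=a\omega\cos\vartheta\,\nabla^\perp\phi+\cO(\mu^{-1}),\qquad W'=a\zeta\cos\vartheta\,\nabla^\perp\phi+\cO(\mu^{-1}),
\end{equation}
which vanish outside $\supp a$. This gives \eqref{w1}. Next,
\[
F(\Phi_*z)-F(z)=\big(Dw-\cB w'+w\cdot\nabla u-w'\cdot\nabla B\big)+\dv(w\otimes w-w'\otimes w').
\]

\emph{The linear part.} The first bracket equals $G(t,x,\theta)$, where
\[
G=\mu\,\partial_\vartheta(\omega W-\zeta W')+DW-\cB W'+W\cdot\nabla u-W'\cdot\nabla B,
\]
and $D,\cB$ now act at fixed $\vartheta$. By \eqref{W}, the mean $\bar G$ of $G$ in $\vartheta$ is $\cO(\mu^{-1})$. In case (A) we have $\omega^2=\zeta^2$, so $G=\cO(1)$. In case (T) we have $G=\cO(\mu)$. Thus $G=\cO(\lambda/\mu)$ in both cases. Applying \eqref{osc} to $G-\bar G$, we write the linear part as $\dv Y+f$, where $Y$ and $f$ are values at $\vartheta=\theta$ of functions that are $\cO(\mu^{-1})$.

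\emph{The quadratic part.} Let $S=\frac12a^2(\omega^2-\zeta^2)\nabla^\perp\phi\otimes\nabla^\perp\phi$. Then
\[
W\otimes W-W'\otimes W'=S+S\cos2\vartheta+\cO(\mu^{-1}).
\]
Since $S\nabla\theta=0$, we have $\dv(S\cos2\theta)=\cos2\theta\,\dv S$, and \eqref{osc} applies to this term too. Replacing $\phi$ by $\varphi$ in $S$ costs $\cO(\mu^{-1})$.

All remainders are now bounded by $\mu^{-1}$ times a power of $\delta^{-1}$ that does not depend on $\mu$. Taking $\mu$ large proves \eqref{w2}.
\end{proof}

\subsection{Blocks over a constant state}

\begin{lemma}\label{block}
Let $a,\hat a\in C_c^\infty(Q)$ be moderate, with $\|a\|_0\le C$, $0\le\hat a\le1$ and $\hat a=1$ on $\supp a$. Let $\bar z=(\bar u,\bar B)$ be constant with $|\bar z|\le1$, and let $0<\varepsilon\le1$. Assume either
\begin{itemize}
\item[(a)] $\bar B=0$, and $T=e\otimes e$ for a unit vector $e$; or
\item[(b)] $|\bar B|\ge\delta^{N_1}$ for a fixed $N_1$, and $T$ is one of the matrices \eqref{T} with $b=\bar B/|\bar B|$.
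\end{itemize}
Then for small $\delta$ there is a map $\Phi$, composed of at most two maps generated by functions supported in $\supp\hat a$, such that $\Phi^{\pm1}$ are moderate and
\[
\|\Phi_*\bar z-\bar z\|_0\le C(\|a\|_0+\varepsilon)+\delta^2,\qquad F(\Phi_*\bar z)=\dv(a^2T+q\,\Id+Y)+f.
\]
Here $q,Y,f$ are supported in $\supp\hat a$, $q$ is moderate, $|q|\le a^2$, and $\|Y\|_0+\|f\|_0\le\delta^2$.
\end{lemma}

\begin{proof}
For a vector $v$, let $\varphi_v$ be the linear function of $x-\bar ut$ with $\nabla^\perp\varphi_v=v$.

In case (a), use a transverse wave with amplitude $\sqrt2a$, $\varphi=\varphi_e$ and $\sigma=t$. Then $(\omega,\zeta)=(1,0)$. For $T=T_0$, use a transverse wave with amplitude $\sqrt2a$, $\varphi=\varphi_b$ and $\sigma=b\cdot(x-\bar ut)/|\bar B|$. Then $(\omega,\zeta)=(0,1)$. In both situations Lemma \ref{wave} gives the claim with $q=0$.

Now let $T=T_\pm$. Put $n=n_\pm$, $\kappa=\pm\varepsilon$ and $\beta=|\bar B|/\sqrt{1+\varepsilon^2}$, so that $\bar B=\beta(n+\kappa n^\perp)$.

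\emph{Step 1: bending the field lines.} The function $\varphi_1=n\cdot(x-\bar ut)+\beta t$ satisfies $D\varphi_1=\cB\varphi_1=\beta$. Apply case (A) of Lemma \ref{wave} with amplitude $\kappa\hat a/2$, phase $\theta_1=\mu_1\varphi_1$ and $K=N_1+3$. We get $\Phi_1$ and $z_1=(u_1,B_1)=\Phi_{1*}\bar z$ with $\|z_1-\bar z\|_0\le\varepsilon+\delta^3$. The force $F(z_1)$ has the form $\dv Y+f$ with $Y,f$ of size at most $\delta^3$. On $\supp a$,
\begin{equation}\label{bent}
\big|\beta^{-1}B_1-\big(n+\kappa g(\theta_1)n^\perp\big)\big|\le C\delta^3 .
\end{equation}

\emph{Step 2: a wave along the bent lines.} Let $\varphi_2=\varphi_{\bar B/\beta}\circ\Phi_1^{-1}$. This function is annihilated by both vector fields attached to $z_1$, and $\nabla^\perp\varphi_2=\beta^{-1}B_1$. By \eqref{bent}, $\frac12\le|\nabla\varphi_2|\le2$ on $\supp a$. Apply case (T) of Lemma \ref{wave} to $z_1$, with $\varphi=\varphi_2$, $\sigma=t$, $K=3$ and amplitude $a\sqrt{2/g(\theta_1)}$. These data are moderate once $\mu_1$ is fixed. Call the resulting map $\Phi_2$, and let $\Phi=\Phi_2\circ\Phi_1$. The bound on $\Phi_*\bar z-\bar z$ follows from \eqref{w1}.

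\emph{Step 3: the stress.} Write $g=g(\theta_1)$. Up to an error $C\delta^3$, the stress in \eqref{w2} is $a^2$ times
\[
\frac1g(n+\kappa gn^\perp)\otimes(n+\kappa gn^\perp)=\frac1g\,n\otimes n+\kappa(n\otimes n^\perp+n^\perp\otimes n)+\kappa^2g\,n^\perp\otimes n^\perp .
\]
The weight $1/g$ was chosen so that the mixed term does not oscillate. On the other hand, by \eqref{T},
\[
T=m\,n\otimes n+\kappa(n\otimes n^\perp+n^\perp\otimes n)+\kappa^2n^\perp\otimes n^\perp .
\]
Since $n\otimes n=\Id-n^\perp\otimes n^\perp$, the stress equals
\[
a^2T+q\,\Id+a^2k(\theta_1)\,n^\perp\otimes n^\perp,
\]
where $q=a^2(g^{-1}-m)$ and $k=\kappa^2(g-1)-(g^{-1}-m)$. The function $k$ has mean zero. As $n^\perp\cdot\nabla\theta_1=0$, the divergence of the last term is $k(\theta_1)(n^\perp\cdot\nabla a^2)n^\perp$. By \eqref{osc} it has the form $\dv Y+f$ with $Y,f$ of size at most $\delta^3$, provided that $\mu_1$ was taken large enough in Step 1. This requirement involves only $a$. The errors add up to at most $C\delta^3\le\delta^2$.
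\end{proof}

\subsection{Almost constant states}

\begin{lemma}\label{freeze}
Let $\Phi^{\pm1}$ be moderate and equal to the identity outside a compact subset of $Q$. There is $N'$ such that, if $\bar z$ is constant, $|\bar z|\le1$ and $\|z-\bar z\|_1\le\delta^{N'}$, then
\[
\|(\Phi_*z-z)-(\Phi_*\bar z-\bar z)\|_0+\|F(\Phi_*z)-F(z)-F(\Phi_*\bar z)\|_0\le\delta^2 .
\]
The same holds if all norms are restricted to a subinterval of times.
\end{lemma}

\begin{proof}
We have $\Phi_*z-\Phi_*\bar z=(\nabla\Phi\,(z-\bar z))\circ\Phi^{-1}$. Its $C^1$ norm is at most $\|z-\bar z\|_1$ times a fixed power of $\delta^{-1}$. The claim follows because $\Phi_*\bar z$ is moderate, $F(\bar z)=0$, and $F$ is a polynomial in its argument and the first derivatives of that argument.
\end{proof}

\section{The construction of $\tilde z$}

Let $z,r,\delta$ be as in Proposition \ref{p1}, and write $R=R(z)$. By Lemma \ref{log} and \eqref{stress},
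\begin{equation}\label{R1}
\|R\|_1+\|\nabla p\|_0\le C\|F(z)\|_1\le C\delta^{-2}.
\end{equation}

\subsection{Conditions on the parameters}
We use two exponents $N_1$ and $N_2\ge4$, to be fixed in Section 7. We take
\begin{equation}\label{par}
\varepsilon=r^{1/3},\qquad\tfrac12\delta^{N_2}\le\ell\le\delta^{N_2}\ \text{ with }\ \ell^{-1}\in4\Z,\qquad\tau=\delta^3\ell .
\end{equation}
Here $\ell$ is a function of $\delta$ alone. We assume that $\delta$ is so small that $\log(1/\ell)\le\delta^{-1}$.

The \emph{rescaled variables} at a point $P$ are given by $(t,x)=P+\ell(t',x')$. In these variables fields and stresses keep their values, forces are multiplied by $\ell$, and generating functions are divided by $\ell^2$.

\subsection{Partition of unity and decomposition of the stress}
Fix an even $\chi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi^2(s-n)=1$. Then $\int\chi^2=1$. Fix twelve even functions $g_i\in C_c^\infty(-\frac12,\frac12)$ with disjoint supports and $\int g_i^2=1$. Choose cut-offs $\hat\chi\in C_c^\infty(-1,1)$ and $\hat g_i\in C_c^\infty(-\frac12,\frac12)$, equal to one on the supports of $\chi$ and $g_i$, such that the $\hat g_i$ still have disjoint supports. For $j\in(\Z/\ell^{-1}\Z)^2$ put
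\[
\chi_j(x)=\chi(x_1/\ell-j_1)\,\chi(x_2/\ell-j_2).
\]

Consider the points $P=(n\tau,\ell j)$ with $n\in\Z$ and $\operatorname{dist}(n\tau,I)<\tau$. If $n\tau\notin I$, the value of a function at $P$ means its value at the nearest point of $I\times\T^2$.
\begin{itemize}
\item If $|B(P)|\ge\delta^{N_1}$, put $\bar z_P=z(P)$. Apply Lemma \ref{geo} to $S=-R(P)$ with $b=B(P)/|B(P)|$.
\item If $|B(P)|<\delta^{N_1}$, put $\bar z_P=(u(P),0)$. Let $c_0/2$ be the largest eigenvalue of $-R(P)$, and let $e$ be a unit eigenvector for it, selected by a fixed rule. Put $T_0=e\otimes e$ and $c_\pm=0$, $T_\pm=0$.
\end{itemize}
For each index $\nu=(n,j,k)$ with $k\in\{0,+,-\}$ we now have a number $c_\nu$ and a matrix $T_\nu$. They satisfy
\begin{equation}\label{dec}
R(P)+\sum_kc_\nu T_\nu\in\R\,\Id,\qquad0\le c_\nu\le Cr^{2/3},
\end{equation}
and $c_\nu=0$ if $R(P)=0$.

\subsection{The main perturbation}
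Let $i=i(\nu)\in\{1,\dots,12\}$ enumerate the pairs $(j\bmod2,k)$. In the rescaled variables at $P$, set
\[
a_\nu=\sqrt{c_\nu}\,g_i(\delta^{-3}t')\chi(x_1')\chi(x_2'),\qquad\hat a_\nu=\hat g_i(\delta^{-3}t')\hat\chi(x_1')\hat\chi(x_2').
\]
These functions are moderate, with absolute exponents. In the original variables the supports of the $\hat a_\nu$ are disjoint. Indeed, indices with different $(n,i)$ are separated in time, and different indices with the same $(n,i)$ are separated in space.

Let $\Phi_\nu$ be the map given by Lemma \ref{block} for $a_\nu,\hat a_\nu,\bar z_P,T_\nu$. If $c_\nu=0$, let it be the identity. Define $\Phi$ to be $\Phi_\nu$, written in the original variables, on the support of $\hat a_\nu$, and the identity elsewhere. The blocks are designed to produce the stress
\[
\Sigma=\sum_\nu c_\nu\,g_i^2(t/\tau-n)\,\chi_j^2\,T_\nu .
\]

\subsection{The correction}
The stress that cancels $R$ is instead
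\[
\bar\Sigma=\sum_\nu c_\nu\,\chi^2(t/\tau-n)\,\chi_j^2\,T_\nu .
\]
By \eqref{R1} and \eqref{dec},
\begin{equation}\label{cancel}
R+\bar\Sigma=\tfrac12(\operatorname{tr}\bar\Sigma)\,\Id+A_0,\qquad\|A_0\|_0\le C\ell\delta^{-2}\le C\delta^2 .
\end{equation}
The function $g_i^2-\chi^2$ is even and has integral zero. So it equals $\gamma_i''$ for some $\gamma_i\in C_c^\infty(-1,1)$. Define
\[
\Gamma=\tau^2\sum_\nu c_\nu\,\gamma_i(t/\tau-n)\,\chi_j^2\,T_\nu,\qquad H=-\Delta^{-1}\nabla^\perp\cdot\dv\Gamma .
\]
Then
\begin{equation}\label{Htt}
\nabla^\perp\partial_t^2H=-\mathbb P\dv(\Sigma-\bar\Sigma).
\end{equation}
Let $\Psi$ be generated by $H$, and set
\[
z_1=(u_1,B_1):=\Phi_*z,\qquad\tilde z:=\Psi_*z_1 .
\]
Both are subsolutions by Lemma \ref{ham}.

\section{Estimates on the new force}

We split the new force as
\[
F(\tilde z)=F(z)+\big(F(\Psi_*z)-F(z)\big)+\big(F(\Psi_*z_1)-F(\Psi_*z)\big),
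\]
and call the two brackets the correction part and the oscillation part.

Apply Lemma \ref{log} with $\rho=\ell$ to the derivatives of $\Gamma$. This gives $|\partial_t^k\nabla^lH|\le C_{k,l}\tau^{2-k}\ell^{-l}\delta^{-1}$. In the rescaled variables, where from now on we drop the primes, it follows that for $|s|\le1$
\begin{equation}\label{Psi}
|\partial_t^k\nabla^lH|\le C_{k,l}\delta^{5-3k},\quad|\nabla^l(\Psi^s-\mathrm{id})|\le C_l\delta^5,\quad|\nabla^l\partial_t\Psi^s|\le C_l\delta^2 .
\end{equation}
Also $\Psi^{\pm1}-\mathrm{id}$ are moderate, and $\|z\|_2\le1$ in these variables.

\begin{lemma}[The correction part]\label{cor}
We have $\|\Psi_*z-z\|_0\le C\delta^2$, $\|\Psi_*z-z\|_{-1}\le C\ell$, and
\[
F(\Psi_*z)-F(z)=\nabla^\perp\partial_t^2H+\dv A_1,\qquad\|A_1\|_0\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{ham}, $\Psi_*z-z=(\nabla^\perp G,\nabla^\perp G')$, where $G=\int_0^1(DH)\circ\Psi^{-s}ds$ and $G'$ is defined in the same way with $\cB H$. In the rescaled variables, \eqref{Psi} bounds $G,G',\nabla G,\nabla G'$ by $C\delta^2$. Stream functions gain a factor $\ell$ on returning to the original variables, so the first two claims follow. Moreover,
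\[
\partial_tG=\int_0^1\Big[\big(\partial_t^2H+\partial_t(u\cdot\nabla H)\big)\circ\Psi^{-s}+\big((\nabla DH)\circ\Psi^{-s}\big)\cdot\partial_t\Psi^{-s}\Big]ds .
\]
Hence $|\partial_tG-\partial_t^2H|\le C\delta^2$, and this quantity is unchanged by the rescaling. The field $\nabla^\perp(\partial_tG-\partial_t^2H)$ is the divergence of an antisymmetric matrix of the same size. Finally, $u\otimes u-B\otimes B$ changes by at most $C\delta^2$.
\end{proof}

\begin{lemma}[The oscillation part]\label{oscpart}
Assume that for every $\nu$ the conclusion of Lemma \ref{freeze} holds for $\Phi_\nu$, $\bar z_P$ and $z$, in the rescaled variables at $P$. Then $\|\tilde z-\Psi_*z\|_0\le Cr^{1/3}$, $\|\tilde z-\Psi_*z\|_{-1}\le C\ell$, and
\[
F(\tilde z)-F(\Psi_*z)=\dv(\Sigma+A_2)+\nabla\tilde q,\qquad\|A_2\|_0\le C\delta^2 .
\]
Here $\tilde q=\sum_\nu q_\nu\circ\Psi^{-1}$, with $q_\nu$ given by Lemma \ref{block}.
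\end{lemma}

\begin{proof}
Lemmas \ref{block} and \ref{freeze}, together with \eqref{dec}, give $\|z_1-z\|_0\le Cr^{1/3}$. Since
\[
\tilde z-\Psi_*z=\big(\nabla\Psi\,(z_1-z)\big)\circ\Psi^{-1},
\]
the first claim follows. This difference is a sum of smooth divergence-free pieces with disjoint supports, one for each $\nu$. Each piece is compactly supported in a square of side $4\ell$, and so has mean zero. This gives the second claim. It also shows that $F(\tilde z)-F(\Psi_*z)=\sum_\nu F_\nu$, where each $F_\nu$ has mean zero at every time.

Fix $\nu$, and pass to the rescaled variables at $P$. By Lemmas \ref{block} and \ref{freeze}, the contribution of $\nu$ to $F(z_1)-F(z)$ is
\[
\dv Z+f_1,\qquad Z=a_\nu^2T_\nu+q_\nu\Id+Y,\qquad\|Y\|_0+\|f_1\|_0\le2\delta^2 .
\]
All these terms are supported in $\supp\hat a_\nu$. Subtracting the identities \eqref{force} for $z_1$ and for $z$, we find on this set that
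\begin{align*}
F_\nu\circ\Psi={}&\nabla\Psi\,(\dv Z+f_1)+2(u_1-u)\cdot\nabla\partial_t\Psi\\
&+(u_1\otimes u_1-B_1\otimes B_1-u\otimes u+B\otimes B):\nabla^2\Psi .
\end{align*}
The fields $z$, $z_1$ and $Z$ are bounded by $C$. So \eqref{piola} and \eqref{Psi} give
\[
F_\nu=\dv\tilde Z+f_2,\qquad\tilde Z=(\nabla\Psi\,Z\,\nabla\Psi^T)\circ\Psi^{-1},\qquad\|f_2\|_0\le C\delta^2 .
\]
The spatial gradient of $a_\nu^2$ is bounded by $C$. Using \eqref{Psi} again,
\[
\big\|\tilde Z-a_\nu^2T_\nu-(q_\nu\circ\Psi^{-1})\,\Id\big\|_0\le C\delta^2 .
\]
Both $\tilde Z$ and $f_2$ are supported in $(-2,2)^2$ in space. Thus $f_2$ has mean zero, and Lemma \ref{square} writes it as the divergence of a matrix of size $C\delta^2$ supported in the same square.

At each time only one pair $(n,i)$ is active, and the corresponding squares have bounded overlap. Summing over $\nu$ completes the proof.
\end{proof}

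\section{Proof of Proposition \ref{p1}}

\noindent\textbf{Step 1. Choice of the parameters.}
The blocks of type (a) in Lemma \ref{block} form a moderate family whose exponents involve neither $N_1$ nor $N_2$. Let $N_a$ be the exponent that Lemma \ref{freeze} gives for this family, and put $N_1=N_a+1$.

With $N_1$ fixed, the blocks of type (b) form a moderate family whose exponents do not involve $N_2$. Let $N_b$ be the exponent for that family, and put $N_2=\max(N_a,N_b,2)+2$.

In the rescaled variables at $P$ we have $\|z-z(P)\|_1\le C\ell\delta^{-1}$ on $Q$. For blocks of type (a), also $|z(P)-\bar z_P|<\delta^{N_1}$. So the hypothesis of Lemma \ref{oscpart} holds when $\delta_*$ is small. All exponents are now absolute constants.

\medskip\noindent\textbf{Step 2. $C^0$ estimates.}
Lemmas \ref{cor} and \ref{oscpart} give $\|\tilde z-z\|_0\le Mr^{1/3}$ and $\|\tilde z-z\|_{-1}\le C\ell\le\delta$.

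\medskip\noindent\textbf{Step 3. $C^2$ estimates.}
In the original variables, the derivatives of $\Phi^{\pm1}$ and $\Psi^{\pm1}$ of order at most three are bounded by an absolute power of $\delta^{-1}$. The definition of $\Psi_*\Phi_*z$ contains no derivative of $z$. Since $\|z\|_2\le\delta^{-1}$, we obtain $\|\tilde z\|_2\le\delta^{-N}$ for an absolute $N$.

\medskip\noindent\textbf{Step 4. The new stress.}
Combine \eqref{stress}, \eqref{cancel}, \eqref{Htt} and Lemmas \ref{cor} and \ref{oscpart}. We get
\[
F(\tilde z)=\dv A+\nabla\pi,\qquad A=A_0+A_1+A_2,\qquad\|A\|_0\le C\delta^2,
\]
where
\[
\nabla\pi=\nabla\big(\tilde q-p+\tfrac12\operatorname{tr}\bar\Sigma\big)+\dv(\Sigma-\bar\Sigma)+\nabla^\perp\partial_t^2H .
\]
The last two terms add up to a gradient by \eqref{Htt}. The force $F(\tilde z)$ and each term of $\nabla\pi$ are bounded by an absolute power of $\delta^{-1}$. Hence $\|\dv A\|_0\le\delta^{-N_3}$ for an absolute $N_3$. Lemma \ref{log} with $\rho=\delta^{N_3+2}$ yields, for small $\delta_*$,
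\[
\|R(\tilde z)\|_0=\|\cR\dv A\|_0\le C\delta^2\log(1/\delta)\le\delta .
\]

\medskip\noindent\textbf{Step 5. Locality in time.}
Near a time $t$, the maps $\Phi$ and $\Psi$ depend on $z$ only through $z(P)$ and $R(P)$ at points with $|n\tau-t|\le\tau$. Both maps are the identity if all these $R(P)$ vanish. This proves the last two assertions. \qed

\section{Proof of Proposition \ref{p2}}

Here Alfv\'en waves suffice, and no correction is needed.

\medskip\noindent\textbf{Step 1. Construction.}
Take $\ell$ as in \eqref{par}, with a new exponent $N_2\ge4$. Consider the points $P=(n\ell,2\ell j)$ with $\operatorname{dist}(n\ell,I)<\ell$, evaluating functions at $P$ by the convention of Section 5. Call $P$ \emph{active} if $j_1\equiv n\pmod2$ and $|B(P)|\ge\delta$. Give $P$ the sign $+$ if $j_2$ is even, and $-$ otherwise.

The cubes $P+\ell Q$ around active points are disjoint. Let $m_n^\pm$ be the number of active points with time index $n$ and sign $\pm$. The hypothesis on discs gives $m_n^\pm\ge C^{-1}d^2\ell^{-2}$.

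Let $P$ be active with sign $\pm$. Write $z(P)=(\bar u,\bar B)$ and $b=\bar B/|\bar B|$. In the rescaled variables at $P$, set
\[
a_P=\Big(\frac{\rho^\pm(n\ell)}{2\ell^2m_n^\pm}\Big)^{1/2}\chi(t)\chi(x_1)\chi(x_2),\qquad\varphi=b\cdot(x-\bar ut)\pm|\bar B|t .
\]
Then $\|a_P\|_1\le Cd^{-1}\|\rho^\pm\|_0^{1/2}\le C$. Apply case (A) of Lemma \ref{wave} to the constant state $z(P)$, with amplitude $a_P/|\bar B|$, $K=2$ and $\mu\ge\delta^{-2}$. The resulting maps form a moderate family whose exponents do not involve $N_2$. Choose $N_2$ so large that Lemma \ref{freeze} applies to them. Let $\Phi$ be the map assembled from them, and put $\hat z=\Phi_*z$.

\medskip\noindent\textbf{Step 2. Estimates on the fields and the stress.}
On an active cube of sign $\pm$,
\begin{equation}\label{pump}
\big|\hat z-z-a_P\cos\theta\,(\pm b^\perp,b^\perp)\big|\le2\delta^2,\qquad|z-z(P)|\le\delta^2 .
\end{equation}
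This gives the bound on $\|\hat z-z\|_0$. Since $b^\perp$ is orthogonal to $\bar B$, it also gives $|\hat B|\ge|B|-\delta$. The bound on $\|\hat z\|_2$ and the locality in time follow as in Section 7.

In each rescaled cube, $F(\hat z)-F(z)=\dv Y+f$, where $Y$ and $f$ are compactly supported and of size $C\delta^2$. The difference $\hat z-z$ is divergence-free and compactly supported in the cube. So it has mean zero at every time, and the same is then true of $f$. By Lemma \ref{square}, $F(\hat z)-F(z)=\dv A$ on $\T^2$ with $\|A\|_0\le C\delta^2$. As in Step 4 of Section 7, we conclude that $\|R(\hat z)-R(z)\|_0\le\delta$.

\medskip\noindent\textbf{Step 3. The energies.}
Expand $E^\pm(\hat z)-E^\pm(z)$ in powers of $\hat z-z$. The linear term is at most $C\delta^2$, by \eqref{pump} and because $\hat z-z$ has mean zero on each square.

On a cube of sign $\pm$, up to errors $C\delta^2$, the field $u\pm B$ changes by $\pm2a_P\cos\theta\,b^\perp$, and $u\mp B$ does not change. One integration by parts gives $|\int a_P^2\cos2\theta\,dx|\le C/\mu$ in the rescaled variables. Summing over the squares, we obtain
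\[
\Big|E^\pm(\hat z)(t)-E^\pm(z)(t)-\sum_n\rho^\pm(n\ell)\,\chi^2(t/\ell-n)\Big|\le C\delta^2 .
\]
The sum differs from $\rho^\pm(t)$ by at most $\ell\delta^{-2}\le\delta^2$. For small $\delta_*$ the total error is at most $\delta$. \qed

\end{document}
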